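\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\e}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\lam}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\les}{\lesssim}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

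\title{Blowup on a sphere in the cubic half-wave equation in $\R^d$, $d\geq 2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the focusing cubic half-wave equation, with or without a rest mass, has smooth solutions of finite energy that blow up in finite time in every dimension $d\geq2$. The equation is energy-critical for $d=2$ and energy-supercritical for $d\geq 3$. The solutions are obtained by lifting a one-dimensional blowup to $\R^d$ through radial symmetry. Their whole mass concentrates on a sphere, and their $H^{1/2}$ and $L^\infty$ norms grow like $(T-t)^{-1}$. The curvature of the sphere enters the blowup dynamics at leading order and gives the radius a universal acceleration.
\end{abstract}

\maketitle

\section{Introduction}

We study the focusing cubic equation
\begin{equation}\label{eq:hw}
 i\pa_t u=Au-|u|^2u,\qquad A=\sqrt{m^2-\Delta},\qquad u:I\times\R^d\to\mathbb{C},
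\end{equation}
where $m\geq0$. It is called the half-wave equation if $m=0$ and the semi-relativistic Schr\"odinger equation if $m>0$. The Cauchy problem is locally well-posed in $H^s$ for $s>d/2$, and a solution keeps its regularity as long as it stays bounded. The flow conserves the mass and the energy
\[
 M(u)=\int|u|^2,\qquad E(u)=\frac12\int \bar u\,Au-\frac14\int|u|^4 .
\]
For $m=0$, the scaling $u\mapsto\mu^{1/2}u(\mu t,\mu x)$ preserves the $\dot H^{(d-1)/2}$ norm. Thus \eqref{eq:hw} is mass-critical for $d=1$, energy-critical for $d=2$, and energy-supercritical for $d\geq3$.

For $d=1$ and $m=0$, Krieger--Lenzmann--Rapha\"el \cite{KLR} constructed blowup solutions of minimal mass. Above the mass-critical exponent one expects blowup to be more common, but the usual tool for proving it is missing. Boulenger--Himmelsbach--Lenzmann \cite{BHL} proved radial blowup for fractional Schr\"odinger equations with dispersion $(-\Delta)^\sigma$ by a localized virial argument. They need $\sigma>1/2$, because they control the error terms by a radial Sobolev inequality which fails in $H^{1/2}$. The half-wave case $\sigma=1/2$ was left open. For this case, Bellazzini--Georgiev--Visciglia \cite{BGV} proved a norm inflation result, which does not show that the lifespan is finite. To our knowledge, no solution of \eqref{eq:hw} with $d\geq2$ was known to blow up in finite time.

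In this paper we construct such solutions for all $d\geq2$ and $m\geq0$. The failure of the radial Sobolev inequality in $H^{1/2}$ means that the nonlinearity can concentrate on a sphere, and this is where we put the singularity. We follow the idea used by Chen \cite{Chen} for the compressible Euler equations: place a lower-dimensional singularity far from the axis of symmetry, relative to its own size, so that the extra dimensions appear only through a small curvature term.

\subsection{Radial symmetry in $\R^d$}\label{sec:radial}

Let $r=|x|$ and $n=(d-1)/2$. A radial function $u=r^{-n}g(r)$ satisfies
\begin{equation}\label{eq:lap}
 -\Delta u=r^{-n}\Big(-g''+\frac{n(n-1)}{r^2}\,g\Big).
\end{equation}
If $g$ is concentrated near $r=1$, then \eqref{eq:hw} becomes, up to a smoothing term,
\begin{equation}\label{eq:1d}
 i\pa_tg=|\pa_r|g-r^{1-d}|g|^2g .
\end{equation}
This is the mass-critical half-wave equation on the line, with a coefficient $r^{1-d}$ that records the curvature of the spheres.

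We use $y$ for the variable on the line, and write $D=|\pa_y|$, $\La=\frac12+y\pa_y$ and $(f,g)=\operatorname{Re}\int_\R f\bar g$. Let $Q$ be the even ground state of
\[
 DQ+Q-Q^3=0,
\]
recalled in Theorem \ref{thm:FL} below, and let
\[
 L_+=D+1-3Q^2,\qquad L_-=D+1-Q^2 .
\]
The operator $L_-$ is nonnegative with kernel $\R Q$. Hence there are an even function $F\perp Q$ and an odd function $G$ with
\begin{equation}\label{eq:FG}
 L_-F=\La Q,\qquad L_-G=-Q' .
\end{equation}
We define the positive constants
\begin{equation}\label{eq:const}
 e_1=(L_-F,F),\qquad e_2=(L_-G,G),\qquad \kappa=\frac{(d-1)\|Q\|_{L^2}^2}{2e_2}.
\end{equation}

\subsection{The main result}

Let $\Sp$ be the unit sphere of $\R^d$, with surface measure $dS$ and area $|\Sp|$. Fix $\chi\in C_c^\infty((\frac12,\frac32))$ with $0\le\chi\le1$ and $\chi=1$ on $[\frac34,\frac54]$. We put the blowup time at $t=0$ and write $\tau=-t$ throughout.

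\begin{theorem}[\bf Main result]\label{thm:main}
Let $d\geq2$, $m\geq0$ and $\nu>0$. There are $\tau_0>0$ and a radial solution $u$ of \eqref{eq:hw}, belonging to $C([-\tau_0,0);H^s(\R^d))$ for every $s$, which blows up at $t=0$. It has the form
\begin{equation}\label{eq:main1}
 u(t,x)=\frac{e^{i\gamma(t)}}{\lam(t)^{1/2}}\,\chi(|x|)\,Q\Big(\frac{|x|-R(t)}{\lam(t)}\Big)+\tilde u(t,x),
 \qquad \|\tilde u\|_{L^\infty}\les1,\quad\|\tilde u\|_{L^2}\les\tau,
\end{equation}
where
\begin{equation}\label{eq:main2}
 \lam=\nu^2\tau^2\big(1+O(\tau^{\frac12})\big),\qquad
 R=1+\frac{\kappa}{2}\tau^2\big(1+O(\tau^{\frac12})\big),\qquad
 \gamma=\frac{1+O(\tau^{\frac12})}{\nu^2\tau}.
\end{equation}
As $t\to0^-$, we have
\begin{equation}\label{eq:main3}
 \tau\|u\|_{L^\infty}\to\frac{Q(0)}{\nu},\qquad
 \tau\|u\|_{\dot H^{1/2}}\to\frac{|\Sp|^{1/2}\|Q\|_{L^2}}{\nu},\qquad
 |u|^2dx\rightharpoonup\|Q\|_{L^2}^2\,dS .
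\end{equation}
The mass and the energy of the solution are
\begin{equation}\label{eq:main4}
 M(u)=|\Sp|\,\|Q\|_{L^2}^2,\qquad E(u)=|\Sp|\Big(2e_1\nu^2+\frac{e_2\kappa^2}{\nu^2}\Big).
\end{equation}
\end{theorem}

\begin{remark}[\bf Radius and mass]
If $u$ solves \eqref{eq:hw} with parameter $mR_*$, then $R_*^{-1/2}u(t/R_*,x/R_*)$ solves it with parameter $m$. So blowup occurs on a sphere of any radius $R_*$, with mass $|\Sp|R_*^{d-1}\|Q\|_{L^2}^2$. In particular, there are smooth blowup solutions of every positive mass.
\end{remark}

\begin{remark}[\bf Scope]
The energy in \eqref{eq:main4} is positive, so these solutions would not be detected by a negative energy criterion. They are special solutions, and we do not claim that they are stable. We also do not treat other powers: the cubic one is singled out by being mass-critical on the line.
\end{remark}

\subsection{Recent results on singularity formation}

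\subsubsection{Half-wave equations}
The minimal mass construction of \cite{KLR} was extended to the mass-critical power $1+2/d$ in two and three dimensions by Georgiev--Li \cite{GL1,GL2}. For recent progress on blowup and blowup rates above the minimal mass, still in the mass-critical case, see Kim--Kwon--Park \cite{KKP} and the references there. For the boson star equation, which is mass-critical and has a Hartree nonlinearity, Fr\"ohlich--Lenzmann \cite{FrL} proved blowup by a virial argument.

\subsubsection{Singularities on spheres}
For the nonlinear Schr\"odinger equation, Rapha\"el \cite{Ra} and Rapha\"el--Szeftel \cite{RS1} lifted the one-dimensional log-log blowup to a sphere. Holmer--Roudenko \cite{HR} and Zwiers \cite{Zw} lifted the two-dimensional one to a circle. Merle--Rapha\"el--Szeftel \cite{MRS} constructed solutions concentrating on a sphere that collapses to a point. In fluid mechanics, Chen \cite{Chen} lifted the planar vorticity blowup of \cite{CCSV} to a sphere of codimension two.

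\vspace{0.1in}
\paragraph{\bf Organization of the paper}
Section \ref{sec:setup} introduces the rescaled equation and explains the strategy. Section \ref{sec:approx} constructs an approximate solution, and Section \ref{sec:lin} estimates the linearized flow around it. Theorem \ref{thm:main} is proved in Section \ref{sec:non}. Two appendices contain the proofs of the technical lemmas.

\section{Setup in the rescaled variables and ideas of the proof}\label{sec:setup}

\subsection{Rescaled coordinates}

Given a width $\lam(t)$ and a radius $R(t)$, we set
\begin{equation}\label{eq:par}
 h=\frac{\lam}{R},\qquad b=-\lam_t,\qquad v=R_t,\qquad \gamma_t=\frac{ds}{dt}=\frac1\lam,
\end{equation}
and we write
\begin{equation}\label{eq:ansatz}
 u(t,x)=\lam^{-1/2}e^{i\gamma}\,W(s,x/R).
\end{equation}
Thus $W$ is a radial function on $\R^d$, concentrated within distance $h$ of the unit sphere. We continue to call its variable $x$, and we put
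\[
 y=\frac{|x|-1}{h},\qquad B=h\sqrt{m^2R^2-\Delta},\qquad \Omega=h\,x\cdot\nabla .
\]
We look for $W$ as a function of $x$ and of five parameters $(h,R,b,v,\beta)$, where $\beta=b_s$. The remaining unknowns are two real functions $a_1,a_2$ of the parameters, which give the laws $v_s=a_1$ and $\beta_s=a_2$. By \eqref{eq:par}, $\pa_s$ then acts as the vector field
\begin{equation}\label{eq:D}
 \cD=-(b+hv)\,h\pa_h+hvR\,\pa_R+\beta\,\pa_b+a_1\pa_v+a_2\pa_\beta ,
\end{equation}
where all derivatives are taken at fixed $x$. Substituting \eqref{eq:ansatz} gives
\begin{equation}\label{eq:err}
\begin{gathered}
 i\pa_tu-Au+|u|^2u=\lam^{-3/2}e^{i\gamma}\,\cE(x/R),\\
 \cE=i\cD W+\tfrac i2bW-iv\,\Omega W-(1+B)W+|W|^2W .
\end{gathered}
\end{equation}

\subsection{The one-dimensional profile}

The only non-elementary result that we use is the following.

\begin{theorem}[\bf Ground state and nondegeneracy \cite{FL}]\label{thm:FL}
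The equation $DQ+Q-Q^3=0$ has a ground state $Q$ which is positive, even, decreasing in $|y|$, belongs to $H^s(\R)$ for all $s$, and satisfies $Q\les\la y\ra^{-2}$. The operator $L_+$ has exactly one negative eigenvalue, and $\ker L_+=\R Q'$. The operator $L_-$ is nonnegative, and $\ker L_-=\R Q$.
\end{theorem}

The last assertion follows from $Q>0$ by the Perron--Frobenius principle; see also \cite{KLR}. Both operators have essential spectrum $[1,\infty)$, so the Fredholm alternative applies to them. In particular there is an even function $\rho$ with $L_+\rho=-F$.

Let $\cK$ be the space of smooth functions on $\R$ with $|f^{(k)}(y)|\les_k\la y\ra^{-2-k}$ for all $k\ge0$. The next lemma collects facts that essentially appear in \cite{KLR}. We prove it in Appendix \ref{app:1d}.

\begin{lemma}[\bf Properties of the profile]\label{lem:1d}
\textup{(a)} The function $Q$ belongs to $\cK$, and $D$ maps $\cK$ to itself. If $f\in H^1$ and $L_+f\in\cK$ or $L_-f\in\cK$, then $f\in\cK$. In particular $F,G,\rho\in\cK$.

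\textup{(b)} We have $L_+\La Q=-Q$ and
\begin{gather}
 \int Q^4=2\|Q\|_{L^2}^2,\qquad (F,\La Q)=(\rho,Q)=e_1,\qquad (G,Q')=-e_2,\label{eq:id1}\\
 (F'+2QFG-\La G,\,Q')=e_2 .\label{eq:id2}
\end{gather}
For every real $f\in\cK$,
\begin{equation}\label{eq:id3}
 2(\La f,L_-f)=(L_-f,f)-\|f\|_{L^2}^2+2(Q\La Q,f^2).
\end{equation}

\textup{(c)} Let $f_1,f_2\in H^{1/2}(\R)$ be real, with $f_1\perp Q,F,G$ and $f_2\perp\rho$. If $(L_+f_1,f_1)+(L_-f_2,f_2)\leq0$, then $f_1=f_2=0$.
\end{lemma}

\subsection{Key observations and ideas of the proof}

\vspace{0.05in}
\noindent\textbf{(a) The curvature is critical.}
In the rescaled variables, the coefficient in \eqref{eq:1d} is $1-(d-1)hy+\cdots$, so the curvature is a perturbation of size $h$. The one-dimensional blowup of \cite{KLR} has $b^2\sim h$, and its dynamics is decided at order $b^2$. The curvature therefore cannot be neglected. We will find that, at leading order,
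\begin{equation}\label{eq:formal}
 h_s=-bh,\qquad b_s=\beta,\qquad v_s=-bv-\kappa h,\qquad
 \beta_s=-b\beta-\frac{e_2}{e_1}\,v\,(bv+2\kappa h).
\end{equation}
A solution with $b$ and $v$ proportional to $h^{1/2}$ and $\beta$ proportional to $h$ must satisfy three algebraic conditions. Two of them coincide and read $bv=-2\kappa h$, and the third is $\beta=-b^2/2$. This leaves a one-parameter family of blowup regimes.

\vspace{0.05in}
\noindent\textbf{(b) No expansion of the nonlocal operator.}
The profile decays only like $y^{-2}$. Through $A$, each part of the sphere interacts with all the others, and a matched expansion to high order would be complicated. We compare $B$ with $D$ only once, with an error $O(h^{3/2})$, which suffices to derive \eqref{eq:formal}. All further corrections are found by inverting operators on $\R^d$. They lie in a class of functions defined by vector fields that commute well with $B$.

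\vspace{0.05in}
\noindent\textbf{(c) Polynomial bounds for the linearized flow.}
The linearized potential has size $\tau^{-2}$, so Gr\"onwall's inequality alone loses a factor $e^{C/\tau}$. Once the phase is removed, however, the potential varies only at the rate $1/\tau$, and the linearized energy loses only a power of $\tau$. This energy fails to be coercive in finitely many directions. We control them by pairing with the derivatives of the approximate solution with respect to its parameters. Since the error of the approximate solution is $O(\tau^\infty)$, we can then solve the equation backward from the blowup time.

\subsection{Comparison with existing works}

In \cite{Chen}, and in the standing ring constructions \cite{Ra,RS1,HR,Zw}, the curvature is negligible in the blowup dynamics, and the lower-dimensional regime persists unchanged. Here it produces a velocity $v$ as large as $b$, whereas $v=O(b^2)$ in \cite{KLR}. It also changes the relation between the energy and the blowup speed: by \eqref{eq:main4}, the energy has a positive minimum over the family.

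The functions $F,G,\rho$ and the terms of the profile that do not involve $h$ come from \cite{KLR}. Minimal mass blowup with a variable coefficient was studied for the Schr\"odinger equation in \cite{RS2}, at a maximum of the coefficient. In \eqref{eq:1d} the coefficient has no critical point. Backward integration from the singularity goes back to Merle \cite{Me}, and the role of the generalized kernel to Weinstein \cite{We}. Approximate solutions of arbitrarily high order were used in a similar way in \cite{MRS} and, for the half-wave equation on the line, in \cite{GLPR}. The high accuracy lets us do without the virial correction to the energy that is needed in \cite{KLR}.

\subsection{Notation}

Implicit constants may depend on $d,m,\nu$ and on the order of any derivatives involved. We write $O(\tau^\infty)$ for a quantity that is $O(\tau^N)$ for every $N$. On $\R^d$ we use
\[
 \la f,g\ra=\operatorname{Re}\int f\bar g\,dx,\qquad (f,g)_h=\frac{\la f,g\ra}{h|\Sp|},\qquad\|f\|_h^2=(f,f)_h .
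\]
If $f$ is radial and supported in $\{\frac14\le|x|\le2\}$, the Sobolev inequality on the line gives
\begin{equation}\label{eq:sob}
 \|f\|_{L^\infty}\les\|f\|_h+\|h\nabla f\|_h .
\end{equation}

\section{Construction of the approximate solution}\label{sec:approx}

\subsection{Functional setting}

Set
\[
 \e=h^{1/2},\qquad q=(q_1,q_2,q_3)=\Big(\frac b\e,\frac v\e,\frac\beta{\e^2}\Big),\qquad
 q_*=\Big(2\nu,-\frac\kappa\nu,-2\nu^2\Big).
\]
The parameters range over the set
\[
 0<\e<\e_0,\qquad |R-1|<\tfrac12,\qquad |q-q_*|<\nu,
\]
where $\e_0$ is small. By a \emph{parameter derivative} we mean one of
\begin{equation}\label{eq:pder}
 h\pa_h,\qquad R\pa_R,\qquad \e\pa_b,\qquad\e\pa_v,\qquad\e^2\pa_\beta .
\end{equation}
Using $\e\pa_\e,\pa_R,\pa_{q}$ in the coordinates $(\e,R,q)$ instead gives the same classes below.

Let $\Sigma^k$ be the class of smooth functions $a$ of the parameters such that $|Pa|\les_P\e^k$ for every product $P$ of parameter derivatives. Thus $b,v\in\Sigma^1$ and $h,\beta\in\Sigma^2$. Let $\cX^k$ be the class of radial functions $f$ on $\R^d$, depending smoothly on the parameters, such that
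\[
 \|Pf\|_{L^\infty}+\|Pf\|_h\les_P\e^k
\]
for every product $P$ of parameter derivatives and of the vector fields $h\pa_{x_j}$ and $\Omega$. The empty product is included in both definitions. The commutator of two of these operators is a multiple of one of them, with coefficient in $\Sigma^0$. So the order of the factors in $P$ is irrelevant.

If $a_1\in\Sigma^2$ and $a_2\in\Sigma^3$, then \eqref{eq:D} is a combination of the operators \eqref{eq:pder} with coefficients in $\Sigma^1$. Therefore
\begin{equation}\label{eq:raise}
 \cD:\Sigma^k\to\Sigma^{k+1},\qquad \cD:\cX^k\to\cX^{k+1}.
\end{equation}

\begin{lemma}\label{lem:map}
If $f\in\cX^k$ and $g\in\cX^l$, then $fg\in\cX^{k+l}$ and $(f,g)_h\in\Sigma^{k+l}$. The operators $\Omega$, $B$ and $(1+B)^{-1}$ map $\cX^k$ to itself.
\end{lemma}

We lift a function $f$ on the line to a radial function on $\R^d$ by
\[
 Jf(x)=\chi(r)\,r^{-n}f\Big(\frac{r-1}{h}\Big),\qquad r=|x| .
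\]

\begin{lemma}[\bf Lifting from $\R$ to $\R^d$]\label{lem:lift}
Let $f,f_1,f_2,f_3\in\cK$ and $g=f_1f_2f_3$. Then $Jf\in\cX^0$, and
\begin{gather}
 h\pa_hJf=-J(yf'),\qquad \Omega Jf-J(f')\in\cX^2,\qquad (Jf_1,Jf_2)_h-(f_1,f_2)\in\Sigma^6,\label{eq:J1}\\
 Jf_1\,Jf_2\,Jf_3-Jg+(d-1)h\,J(yg)\in\cX^4,\label{eq:J2}\\
 BJf-J(Df)\in\cX^3 .\label{eq:J3}
\end{gather}
\end{lemma}

Both lemmas are proved in Appendix \ref{app:op}.

\subsection{The linearized operators in $\R^d$}

On real radial functions, define
\[
 L_+^h=1+B-3(JQ)^2,\qquad L_-^h=1+B-(JQ)^2 .
\]
By Lemma \ref{lem:lift},
\begin{equation}\label{eq:LJ}
 L_\pm^hJ\phi-J(L_\pm\phi)\in\cX^2\qquad\text{for }\phi\in\cK .
\end{equation}
To pass in the other direction, we associate with a radial function $f$ the function
\[
 f^\flat(y)=(\chi r^nf)(1+hy)
\]
on the line. Then $(f,J\phi)_h=(f^\flat,\phi)$, and
\begin{equation}\label{eq:flat}
 \|f^\flat\|_{H^\theta(\R)}\les\|(1+B)^\theta f\|_h,\qquad\theta=0,\tfrac12,1 .
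\end{equation}
The cases $\theta=0,1$ are immediate, and $\theta=\frac12$ follows by interpolation.

\begin{lemma}[\bf Inversion]\label{lem:inv}
Let $\e_0$ be small. For every real $g\in\cX^k$, each of the equations
\[
 L_+^hf+\alpha\,JG=g,\qquad\qquad L_-^hf+\alpha\,J\rho=g
\]
has a real solution $(f,\alpha)\in\cX^k\times\Sigma^k$.
\end{lemma}

\begin{proof}
Let $(L,c,\phi_0,\psi)$ be $(L_+,3,Q',G)$ in the first case and $(L_-,1,Q,\rho)$ in the second. Then $\ker L=\R\phi_0$, and $(\psi,\phi_0)\neq0$ by \eqref{eq:id1}. Consider
\[
 \mathbf L(f,\alpha)=\big(L^hf+\alpha J\psi,\ (f,J\phi_0)_h\big),\qquad
 \mathbf L:H^1_{\rm rad}\times\R\to L^2_{\rm rad}\times\R .
\]
It is a compact perturbation of $(f,\alpha)\mapsto((1+B)f,\alpha)$, so it is Fredholm of index zero.

\vspace{0.05in}
\textbf{Step 1. Uniform invertibility.} We claim that for small $h$,
\begin{equation}\label{eq:unif}
 \|(1+B)f\|_h+|\alpha|\les\|L^hf+\alpha J\psi\|_h+|(f,J\phi_0)_h| .
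\end{equation}
Otherwise there are $h_j\to0$, $R_j$ and $(f_j,\alpha_j)$ for which the left side equals $1$ and the right side tends to $0$. By \eqref{eq:flat}, we may assume that $f_j^\flat\rightharpoonup f_\infty$ in $H^1(\R)$ and $\alpha_j\to\alpha_\infty$. Testing against $J\phi$ with $\phi\in C_c^\infty(\R)$ and using \eqref{eq:LJ}, we find
\[
 Lf_\infty+\alpha_\infty\psi=0,\qquad (f_\infty,\phi_0)=0 .
\]
Pairing the first equation with $\phi_0$ gives $\alpha_\infty=0$. Then $f_\infty=0$, since $\ker L=\R\phi_0$. By Rellich's theorem and the decay of $Q$,
\[
 \|(JQ)^2f_j\|_{h_j}\les\|Q^2f_j^\flat\|_{L^2}\to0 .
\]
Hence $\|(1+B)f_j\|_{h_j}\to0$, which contradicts the normalization. So \eqref{eq:unif} holds and $\mathbf L$ is invertible.

\vspace{0.05in}
\textbf{Step 2. Derivatives.} Let $(f,\alpha)=\mathbf L^{-1}(g,0)$. The operator $\mathbf L$ depends smoothly on the parameters, and its parameter derivatives of all orders are uniformly bounded for the norms in \eqref{eq:unif}. Differentiating the equation, we obtain by induction that $\alpha\in\Sigma^k$ and that $\|(1+B)Pf\|_h\les\e^k$ for every product $P$ of parameter derivatives. Now write
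\begin{equation}\label{eq:res}
 f=(1+B)^{-1}\big(c(JQ)^2f-\alpha J\psi+g\big).
\end{equation}
The resolvent and its parameter derivatives gain one derivative $h\nabla$ in $L^2$. So a second induction gives $\|(h\nabla)^jPf\|_h\les\e^k$ for all $j$. The function $(JQ)^2f$ is supported in a fixed annulus. There $\Omega$ is a combination of the $h\pa_{x_j}$ with smooth coefficients, and \eqref{eq:sob} applies. Thus $(JQ)^2f\in\cX^k$. By \eqref{eq:res} and Lemma \ref{lem:map}, $f\in\cX^k$.
\end{proof}

\begin{lemma}[\bf Coercivity]\label{lem:coer}
Let $\e_0$ be small. There are $c,C>0$ such that every radial $f=f_1+if_2\in H^{1/2}(\R^d)$ satisfies
\[
 (L_+^hf_1,f_1)_h+(L_-^hf_2,f_2)_h\geq c\,((1+B)f,f)_h-C\sum_{Z\in\{iQ,\,iF,\,iG,\,\rho\}}(if,JZ)_h^2 .
\]
\end{lemma}

\begin{proof}
Suppose not. Then there are $h_j\to0$, $R_j$ and $f_j$ with $((1+B)f_j,f_j)_{h_j}=1$, for which the left side has upper limit at most $0$ and the four pairings tend to $0$. By \eqref{eq:flat}, we may assume that $f_j^\flat\rightharpoonup g=g_1+ig_2$ in $H^{1/2}(\R)$. The limit satisfies $g_1\perp Q,F,G$ and $g_2\perp\rho$.

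For $\phi\in C_c^\infty(\R)$, Lemma \ref{lem:lift} and the Cauchy--Schwarz inequality give
\[
 (g,(1+D)\phi)=\lim_j\,(f_j,(1+B)J\phi)_{h_j}\leq((1+D)\phi,\phi)^{1/2}.
\]
Hence $((1+D)g,g)\leq1$. The potential terms converge by Rellich's theorem and the decay of $Q$, so $\int Q^2(3g_1^2+g_2^2)\geq1$. Therefore $g\neq0$ and $(L_+g_1,g_1)+(L_-g_2,g_2)\leq0$. This contradicts Lemma \ref{lem:1d}(c).
\end{proof}

\subsection{The profile to all orders}

Let
\[
 \sigma=bF+vG,\qquad a_1^0=-bv-\kappa h .
\]
We define $w_2\perp Q'$ by
\begin{equation}\label{eq:w2}
 L_+w_2=-\beta F-a_1^0G-b\La\sigma+v\sigma'+Q\sigma^2-(d-1)h\,yQ^3 .
\end{equation}
To see that this is possible, note that the odd part of the right side is
\[
 bv\,\big(G+F'+2QFG-\La G\big)+h\,\big(\kappa G-(d-1)yQ^3\big).
\]
The first bracket is orthogonal to $Q'$ by \eqref{eq:id1} and \eqref{eq:id2}. The pairing of the second with $Q'$ is $-\kappa e_2+\frac{d-1}4\int Q^4$, which vanishes by \eqref{eq:const} and \eqref{eq:id1}. Thus $w_2$ is a linear combination of real functions in $\cK$ with coefficients $\beta,b^2,bv,v^2,h$. The function multiplying $\beta$ is $\rho$. We set
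\[
 w=Q+i\sigma+w_2 .
\]

\begin{proposition}\label{prop:profile}
There are $W\in\cX^0$ and real $a_1\in\Sigma^2$, $a_2\in\Sigma^3$ such that the error $\cE$ in \eqref{eq:err} belongs to $\cX^k$ for every $k$. They satisfy
\begin{gather}
 W-Jw\in\cX^3,\qquad a_1+bv+\kappa h\in\Sigma^3,\label{eq:P1}\\
 \|W\|_h^2-\big(\|Q\|_{L^2}^2+2e_1\beta+e_1b^2-e_2v^2\big)\in\Sigma^3,\label{eq:P2}\\
 a_2+b\beta+\frac{e_2}{e_1}\,v\,(bv+2\kappa h)\in\Sigma^4 .\label{eq:P3}
\end{gather}
\end{proposition}

We note for later use that $W-Jw\in\cX^3$ implies
\begin{equation}\label{eq:tan}
 W-JQ,\quad \pa_bW-iJF,\quad\pa_vW-iJG,\quad\pa_\beta W-J\rho\ \in\ \cX^1 .
\end{equation}

\begin{proof}
\textbf{Step 1. The first three orders.} Take $(W,a_1,a_2)=(Jw,a_1^0,0)$. By Lemma \ref{lem:lift}, modulo $\cX^3$ we have
\begin{gather*}
 i\cD W+\tfrac i2bW\equiv J\big(-\beta F-a_1^0G+ib\La w\big),\qquad v\,\Omega W\equiv vJ(w'),\\
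 BW\equiv J(Dw),\qquad |W|^2W\equiv J\big(|w|^2w-(d-1)h\,yQ^3\big).
\end{gather*}
Up to terms with coefficients in $\Sigma^3$,
\[
 |w|^2w=Q^3+iQ^2\sigma+3Q^2w_2+Q\sigma^2 .
\]
The terms of order $0$ in $\cE$ cancel by the equation of $Q$. Those of order $1$ are $iJ(-L_-\sigma+b\La Q-vQ')$, which vanishes by \eqref{eq:FG}. Those of order $2$ cancel by \eqref{eq:w2}. Hence $\cE\in\cX^3$.

\vspace{0.05in}
\textbf{Step 2. Iteration.} Suppose that $(W,a_1,a_2)$ satisfies \eqref{eq:P1}, that $a_2\in\Sigma^3$, and that $\cE\in\cX^k$ for some $k\geq3$. Add $f=f_1+if_2\in\cX^k$ to $W$, and add real $\alpha_1,\alpha_2\in\Sigma^k$ to $a_1,a_2$. Then $\cE$ changes by
\[
 i(\alpha_1\pa_v+\alpha_2\pa_\beta)(W+f)+\big(i\cD+\tfrac i2b-iv\Omega\big)f-(1+B)f+|W+f|^2(W+f)-|W|^2W .
\]
We have $(\alpha_1\pa_v+\alpha_2\pa_\beta)f\in\cX^{2k-2}\subset\cX^{k+1}$. By \eqref{eq:raise} and \eqref{eq:tan}, the change is therefore
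\begin{equation}\label{eq:change}
 -\big(L_+^hf_1+\alpha_1JG\big)-i\big(L_-^hf_2-\alpha_2J\rho\big)\qquad\text{modulo }\cX^{k+1}.
\end{equation}
By Lemma \ref{lem:inv}, we can choose the corrections so that the two brackets equal $\operatorname{Re}\cE$ and $\operatorname{Im}\cE$. The new error lies in $\cX^{k+1}$, and the other hypotheses are preserved.

We sum the corrections as in Borel's lemma. Multiply the correction of order $k$ by a smooth cutoff in $\e/\e_k$, equal to $1$ near $0$. Choose $\e_k$ so small that the result is bounded by $2^{-k}\e^{k-1}$ after applying any product $P$ of at most $k$ factors. The series then converges. For each $k\geq3$, its sum differs from the approximation with error in $\cX^k$ by an element of $\cX^k\times\Sigma^k\times\Sigma^k$. By \eqref{eq:change}, its error lies in $\cX^k$. This proves the first assertion and \eqref{eq:P1}.

\vspace{0.05in}
\textbf{Step 3. The mass.} By \eqref{eq:J1} and \eqref{eq:P1}, modulo $\Sigma^3$,
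\[
 \|W\|_h^2\equiv\|Q\|_{L^2}^2+\|\sigma\|_{L^2}^2+2(Q,w_2).
\]
Since $Q=-L_+\La Q$, equation \eqref{eq:w2} and parity give
\[
 (Q,w_2)=e_1\beta+b(\La\sigma,\La Q)-v(\sigma',\La Q)-(Q\La Q,\sigma^2).
\]
From $L_-\sigma=b\La Q-vQ'$ and $(\La Q)'=\La(Q')+Q'$, we get
\[
 b(\La\sigma,\La Q)=(\La\sigma,L_-\sigma)+v(\La\sigma,Q'),\qquad (\sigma',\La Q)=(\La\sigma,Q')+e_2v .
\]
Applying \eqref{eq:id3} to $\sigma$, we obtain
\[
 \|\sigma\|_{L^2}^2+2(Q,w_2)=2e_1\beta+(L_-\sigma,\sigma)-2e_2v^2 .
\]
Since $(L_-\sigma,\sigma)=e_1b^2+e_2v^2$, this proves \eqref{eq:P2}.

\vspace{0.05in}
\textbf{Step 4. The law for $\beta$.} We pair $\cE$ with $iW$. We use $(\Omega W,W)_h=-\frac d2h\|W\|_h^2$, and we account for the factor $1/h$ in $(\cdot,\cdot)_h$. This gives
\[
 \cD\|W\|_h^2+(d-1)hv\,\|W\|_h^2=2(\cE,iW)_h\in\Sigma^4 .
\]
Inserting \eqref{eq:P2} and using \eqref{eq:raise}, we find
\[
 2e_1a_2+2e_1b\beta-2e_2v\,a_1+(d-1)\|Q\|_{L^2}^2\,hv\in\Sigma^4 .
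\]
Now \eqref{eq:P3} follows from \eqref{eq:P1} and $(d-1)\|Q\|_{L^2}^2=2\kappa e_2$.
\end{proof}

\subsection{The reduced dynamics}

\begin{proposition}\label{prop:ode}
The vector field $\lam^{-1}(\pa_\gamma+\cD)$, where $\lam=R\e^2$, has an integral curve $(\gamma,\e,R,q)(t)$ on an interval $[-\tau_0,0)$ such that
\[
 \e=\nu\tau\big(1+O(\tau^{\frac12})\big),\qquad q=q_*+O(\tau^{\frac12}),
\]
and such that \eqref{eq:main2} holds.
\end{proposition}

\begin{proof}
By \eqref{eq:D}, we have
\[
 \cD\e=-\tfrac12\e^2(q_1+\e^2q_2),\qquad \cD R=\e^3q_2R .
\]
By \eqref{eq:P1} and \eqref{eq:P3}, modulo $\Sigma^2$,
\[
 \cD q\equiv\e\,\Big(q_3+\tfrac12q_1^2,\ \ -\tfrac12(q_1q_2+2\kappa),\ \ -\frac{e_2}{e_1}\,q_2\,(q_1q_2+2\kappa)\Big).
\]
The right side vanishes at $q=q_*$. Since $q_1>\nu$, we may use $\vartheta=-\log\e$ as the independent variable. Then $Y=(R-1,q-q_*)$ must solve
\[
 \frac{dY}{d\vartheta}=\mathsf MY+\Phi(\vartheta,Y),\qquad
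 |\Phi|\les|Y|^2+e^{-\vartheta},\qquad|\pa_Y\Phi|\les|Y|+e^{-\vartheta},
\]
with a constant matrix $\mathsf M$.

Choose $\delta\in(\frac12,1)$ such that no eigenvalue of $\mathsf M$ has real part $-\delta$. We integrate forward from $\vartheta_0$ on the spectral subspace where the real part is less than $-\delta$, and backward from infinity on the complementary one. This defines a right inverse of $\frac d{d\vartheta}-\mathsf M$. It is bounded for the norm $\sup_{\vartheta\geq\vartheta_0}e^{\delta\vartheta}|Y|$, uniformly in $\vartheta_0$. For large $\vartheta_0$, its composition with $\Phi$ is a contraction of the unit ball. We obtain a solution with $|Y|\leq\e^\delta$.

In the original time,
\[
 \e_t=-\frac{q_1+\e^2q_2}{2R}=-\nu+O(\e^\delta).
\]
So $\e$ reaches $0$ in finite time, which we take to be $t=0$. This gives the laws for $\e$, $q$ and $\lam$. Integrating $R_t=\e q_2=-\kappa\tau(1+O(\tau^{1/2}))$ and $\gamma_t=1/\lam$ gives those for $R$ and $\gamma$.
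\end{proof}

\section{Linear stability analysis}\label{sec:lin}

\subsection{Linearization around the approximate solution}

We use the coordinates
\[
 p=(p_0,\dots,p_5)=(\gamma,\log\e,R,q_1,q_2,q_3),
\]
and we write
\[
 \mathbf u(p)=\lam^{-1/2}e^{i\gamma}W(\cdot/R),\qquad \lam^{-1}(\pa_\gamma+\cD)=\sum_{k=0}^5V_k(p)\,\pa_{p_k}.
\]
The coefficients $V_k$ do not depend on $\gamma$. By \eqref{eq:raise},
\begin{equation}\label{eq:V}
 V_0=\lam^{-1}\in\Sigma^{-2},\qquad V_k\in\Sigma^{-1}\quad(1\le k\le5).
\end{equation}
By \eqref{eq:err} and Proposition \ref{prop:profile},
\begin{equation}\label{eq:inv}
 i\sum_kV_k\pa_{p_k}\mathbf u-A\mathbf u+|\mathbf u|^2\mathbf u=\Psi(p),\qquad
 \|\Psi\|_{H^s}+\|\pa_p\Psi\|_{H^s}\les_{s,N}\e^N
\end{equation}
for all $s$ and $N$.

Let $p(t)$ be the curve from Proposition \ref{prop:ode}. Our approximate solution is $U(t)=\mathbf u(p(t))$. It satisfies
\[
 \|\nabla^jU\|_{L^\infty}\les\tau^{-1-2j},\qquad \|U\|_{H^s}\les\tau^{-2s}\quad(s\geq0).
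\]
The linearized equation is
\begin{equation}\label{eq:lin}
 \pa_tf=\cA f,\qquad\cA f=-i(A-\cV)f,\qquad\cV f=2|U|^2f+U^2\bar f .
\end{equation}
It is well-posed in both time directions in every $H^s$, and it preserves radial symmetry. Let $\cU(t,t')$ be its real-linear propagator on radial functions.

\begin{proposition}\label{prop:lin}
Let $\tau_0$ be small. For every $s=k+\frac12$ with $k\in\{0,1,2,\dots\}$, there is $C_s$ such that
\[
 \|\cU(t,t')\|_{H^s\to H^s}\leq C_s\,|t'|^{-C_s},\qquad-\tau_0\leq t\leq t'<0 .
\]
\end{proposition}

The rest of this section proves the proposition. By density, we may consider a radial solution $f$ of \eqref{eq:lin} that belongs to all Sobolev spaces.

\subsection{Estimate of the neutral directions}

Let $Z_j(t)=\pa_{p_j}\mathbf u(p(t))$. The $L^2$ norms of these functions are bounded by a negative power of $\tau$. Differentiating \eqref{eq:inv} in $p_j$ gives
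\[
 \pa_tZ_j=\cA Z_j-\sum_k(\pa_{p_j}V_k)Z_k+O(\tau^\infty)\quad\text{in }L^2 .
\]
The operator $A-\cV$ is symmetric for $\la\cdot,\cdot\ra$. Hence $\la i\cA f,g\ra+\la if,\cA g\ra=0$, and
\[
 \frac d{dt}\la if,Z_j\ra=-\sum_k(\pa_{p_j}V_k)\la if,Z_k\ra+O(\tau^\infty)\|f\|_{L^2}.
\]
Define $\xi\in\R^6$ by
\[
 \xi_0=\tau^{-1}\la if,Z_0\ra,\qquad \xi_j=\la if,Z_j\ra\quad(1\le j\le5).
\]
We have $\pa_{p_0}V_k=0$. By \eqref{eq:V}, the only other coefficients larger than $1/\tau$ are the $\pa_{p_j}V_0=O(\tau^{-2})$, and they multiply $\tau\xi_0$. Therefore
\begin{equation}\label{eq:xi}
 \Big|\frac{d\xi}{dt}\Big|\les\frac{|\xi|}{\tau}+O(\tau^\infty)\|f\|_{L^2}.
\end{equation}

\subsection{The $H^{1/2}$ estimate}

For any function $g$, set
\[
 \cH(g)=\la(A+\lam^{-1}-\cV)g,g\ra,\qquad\cN(g)=\la(A+\lam^{-1})g,g\ra .
\]
Since $\|U\|_{L^\infty}^2\les\lam^{-1}$, we have $|\cH|\les\cN$.

\vspace{0.05in}
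\paragraph{\bf Time derivative}
Suppose that $\pa_tg=\cA g+S$. Put $\hat g=e^{-i\gamma}g$ and $\hat U=e^{-i\gamma}U$, and define $\hat\cV$ as $\cV$ with $\hat U$ in place of $U$. Since $\gamma_t=1/\lam$,
\[
 \pa_t\hat g=-i(A+\lam^{-1}-\hat\cV)\hat g+e^{-i\gamma}S,\qquad \cH(g)=\la(A+\lam^{-1}-\hat\cV)\hat g,\hat g\ra .
\]
So only the source and the time derivatives of the coefficients contribute to $\frac d{dt}\cH(g)$. We have $|\pa_t\lam^{-1}|\les(\tau\lam)^{-1}$. Moreover,
\[
 \pa_t\hat U=\lam^{-3/2}\big(\cD W+\tfrac12bW-v\Omega W\big)(\cdot/R),
\]
and the bracket lies in $\cX^1$. Hence $\|\hat U\|_{L^\infty}\|\pa_t\hat U\|_{L^\infty}\les\e\lam^{-2}\les(\tau\lam)^{-1}$. We conclude that
\begin{equation}\label{eq:dH}
 \Big|\frac d{dt}\cH(g)\Big|\les\frac{\|g\|_{L^2}^2}{\tau\lam}+\cN(g)^{1/2}\cN(S)^{1/2}.
\end{equation}
No symmetry of $g$ was used here.

\vspace{0.05in}
\paragraph{\bf Coercivity}
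Write $f=\lam^{-1/2}e^{i\gamma}\varphi(\cdot/R)$ with $\varphi=\varphi_1+i\varphi_2$, and let $c_R=|\Sp|R^{d-1}$. Then
\[
 \cN(f)=\frac{c_R}\lam\,((1+B)\varphi,\varphi)_h .
\]
By \eqref{eq:tan}, $W-JQ=O(\e)$ in $L^\infty$, so
\[
 \cH(f)=\frac{c_R}\lam\Big[(L_+^h\varphi_1,\varphi_1)_h+(L_-^h\varphi_2,\varphi_2)_h+O(\e)\|\varphi\|_h^2\Big].
\]
Under the same rescaling, $Z_0,Z_3,Z_4,Z_5$ correspond to $iW$, $\e\pa_bW$, $\e\pa_vW$, $\e^2\pa_\beta W$. Thus \eqref{eq:tan} also gives
\[
 |(i\varphi,JZ)_h|\les\e^{-2}|\xi|+\e\|\varphi\|_h,\qquad Z\in\{iQ,iF,iG,\rho\}.
\]
For small $\tau_0$, Lemma \ref{lem:coer} now yields $\cH(f)\geq c\,\cN(f)-C\tau^{-6}|\xi|^2$. After decreasing $\tau_0$, the quantity
\[
 I_0=\cH(f)+\tau^{-7}|\xi|^2
\]
is therefore comparable to $\cN(f)+\tau^{-7}|\xi|^2$. By \eqref{eq:xi} and \eqref{eq:dH} with $S=0$,
\begin{equation}\label{eq:I0}
 \Big|\frac{dI_0}{dt}\Big|\les\frac{I_0}\tau,\qquad \|f\|_{H^{1/2}}^2\les I_0\les\tau^{-C}\|f\|_{H^{1/2}}^2 .
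\end{equation}

\subsection{Higher order estimates}

Let $k\geq1$ and $s=k+\frac12$. In this subsection $C$ may depend on $k$. For $|\alpha|=k$, the function $\pa^\alpha f$ solves the linearized equation with source $S=i[\pa^\alpha,\cV]f$, and
\[
 \cN(S)^{1/2}\les\tau^{-C}\|f\|_{H^{s-1}} .
\]
Put $X=\|f\|_{H^s}^{2-1/k}\|f\|_{H^{1/2}}^{1/k}$. By interpolation,
\[
 \|f\|_{H^k}^2+\|f\|_{H^{s-1}}\|f\|_{H^s}\les X .
\]
So \eqref{eq:dH} gives
\[
 \Big|\frac d{dt}\cH(\pa^\alpha f)\Big|+\Big|\cH(\pa^\alpha f)-\|\pa^\alpha f\|_{\dot H^{1/2}}^2\Big|\les\tau^{-C}X .
\]
For a large number $K$, define
\[
 I_k=I_0+\tau^K\sum_{|\alpha|=k}\cH(\pa^\alpha f),\qquad I_k^*=I_0+\tau^K\|f\|_{H^s}^2 .
\]
Then $\tau^{K-C}X\les\tau^{K/(2k)-C}I_k^*$, with a constant independent of $K$. Since $\tau\leq\tau_0<1$, we can choose $K$ so large that $I_k$ is comparable to $I_k^*$ and
\begin{equation}\label{eq:Ik}
 \Big|\frac{dI_k}{dt}\Big|\les\frac{I_k}{\tau}.
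\end{equation}

\begin{proof}[Proof of Proposition \ref{prop:lin}]
Integrating \eqref{eq:I0} or \eqref{eq:Ik} gives $I_k(t)\leq|t/t'|^{C}I_k(t')$ for $t\leq t'<0$. At each time, $I_k$ is comparable to $\|f\|_{H^s}^2$ up to powers of $\tau$. Since $|t'|\leq|t|<1$, the proposition follows.
\end{proof}

\section{Nonlinear estimates and blowup}\label{sec:non}

\subsection{Construction of the exact solution}

\begin{proposition}\label{prop:exact}
After decreasing $\tau_0$, there is a radial solution $u=U+\eta$ of \eqref{eq:hw} on $[-\tau_0,0)$ such that, for every $s$, $\eta$ is continuous in $H^s$ and $\|\eta(t)\|_{H^s}=O(\tau^\infty)$.
\end{proposition}

\begin{proof}
By \eqref{eq:inv}, the equation for $\eta$ is
\[
 \pa_t\eta=\cA\eta+i\big(\cR(\eta)+\Psi\big),\qquad\cR(\eta)=2|\eta|^2U+\eta^2\bar U+|\eta|^2\eta .
\]
We solve it in the form
\begin{equation}\label{eq:duh}
 \eta(t)=-\int_t^0\cU(t,t')\big[i\cR(\eta)+i\Psi\big](t')\,dt' .
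\end{equation}
Fix $s=k+\frac12>\frac d2$ and $N\geq C_s+2s$. Consider the continuous radial functions $\eta:[-\tau_1,0)\to H^s$ with
\[
 \|\eta\|_{s,N}=\sup_t\,\tau^{-N}\|\eta(t)\|_{H^s}\leq1 .
\]
Since $H^s$ is an algebra and $\|U\|_{H^s}\les\tau^{-2s}$, any two such functions satisfy
\[
 \|\cR(\eta)-\cR(\eta')\|_{H^s}\les\tau^{2N-2s}\|\eta-\eta'\|_{s,N}.
\]
By Proposition \ref{prop:lin}, the right side of \eqref{eq:duh} has Lipschitz constant
\[
 O\big(\tau_1^{N-C_s-2s+1}\big)=O(\tau_1).
\]
Its value at $\eta=0$ has norm $O(\tau_1)$, because $\Psi=O(\tau^\infty)$ in $H^s$. For small $\tau_1$ it therefore has a unique fixed point $\eta$ in the unit ball. We take this $\tau_1$ as the new $\tau_0$.

Now let $s'\geq s$ be a half-integer, and let $N'\geq N$ be large. The same argument gives a fixed point with $\|\eta'\|_{s',N'}\leq1$ on a shorter interval. There it also lies in the unit ball for $(s,N)$, so $\eta'=\eta$ by uniqueness. Thus $\|\eta\|_{H^{s'}}\leq\tau^{N'}$ near $t=0$. Since $u$ is bounded on compact subintervals of $[-\tau_0,0)$, its $H^{s'}$ regularity persists on the whole interval.
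\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

Let $u$ be the solution from Proposition \ref{prop:exact}. The laws \eqref{eq:main2} were proved in Proposition \ref{prop:ode}.

\vspace{0.05in}
\textbf{Step 1. The profile.} We have $W-JQ\in\cX^1$. After undoing the scaling, this difference is $O(\lam^{-1/2}\e)=O(1)$ in $L^\infty$ and $O(\e)=O(\tau)$ in $L^2$. Next,
\[
 \chi(r/R)(r/R)^{-n}-\chi(r)=O(|r-R|+\tau^2),
\]
and the left side is supported in a fixed annulus. Since $yQ\in L^2\cap L^\infty$, replacing $\chi(r/R)(r/R)^{-n}$ by $\chi(r)$ produces a still smaller error. As $\eta=O(\tau^\infty)$, we obtain \eqref{eq:main1}.

\vspace{0.05in}
\textbf{Step 2. Blowup.} The first and third limits in \eqref{eq:main3} follow from \eqref{eq:main1} and \eqref{eq:main2}. So does the value of the conserved mass. By Lemma \ref{lem:lift} and \eqref{eq:id1},
\[
 \lam\la AU,U\ra=|\Sp|R^{d-1}(BW,W)_h\ \to\ |\Sp|\,(DQ,Q)=|\Sp|\,\|Q\|_{L^2}^2 .
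\]
Since $A-|\nabla|$ is bounded on $L^2$, this gives the second limit in \eqref{eq:main3}. In particular, the solution cannot be continued to $t=0$.

\vspace{0.05in}
\textbf{Step 3. The energy.} By \eqref{eq:P1}, Lemma \ref{lem:lift} and $(yQ^3,Q)=0$,
\[
 \tfrac12((1+B)W,W)_h-\tfrac14(|W|^2W,W)_h=\tfrac12((1+D)w,w)-\tfrac14\int|w|^4+O(\e^3).
\]
The function $Q$ is a critical point of the functional on the right, with critical value $\frac12\|Q\|_{L^2}^2$. Hence the right side equals
\[
 \tfrac12\|Q\|_{L^2}^2+\tfrac12(e_1b^2+e_2v^2)+O(\e^3).
\]
Subtracting $\frac12\|W\|_h^2$ and using \eqref{eq:P2}, we get
\[
 E(U)=\frac{|\Sp|R^{d-1}}{\lam}\big(e_2v^2-e_1\beta+O(\e^3)\big)=|\Sp|R^{d-2}\big(e_2q_2^2-e_1q_3+O(\e)\big).
\]
The energy of $u$ is conserved, and $E(u)-E(U)=O(\tau^\infty)$. Letting $t\to0^-$, so that $(R,q)\to(1,q_*)$, we obtain \eqref{eq:main4}. \qed

\appendix

\section{Properties of the one-dimensional profile}\label{app:1d}

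\begin{proof}[Proof of Lemma \ref{lem:1d}]
(a) Let $\cK_j$ be the space of smooth $f$ such that $\La^l\pa_y^kf=O(\la y\ra^{-2})$ for all $l\leq j$ and all $k$. Then $\cK=\bigcap_j\cK_j$. The operator $T=(1+D)^{-1}$ has the kernel
\[
 \frac1\pi\int_0^\infty\frac{te^{-t}}{t^2+y^2}\,dt,
\]
which is integrable and $O(y^{-2})$. Also,
\[
 Df(y)=\frac1{2\pi}\int_\R\frac{2f(y)-f(y+z)-f(y-z)}{z^2}\,dz .
\]
So $T$ and $D$ preserve $\cK_0$. Since $[D,\La]=D$ and $[\La,T]=T-T^2$, they preserve each $\cK_j$.

All derivatives of $Q$ are bounded, and $Q\les\la y\ra^{-2}$. Differentiating $Q=T(Q^3)$ shows by induction that $Q\in\cK_0$. If $Q\in\cK_j$, then $Q^3\in\cK_{j+1}$, because the extra decay of the product absorbs one more factor $y$. Hence $Q\in\cK_{j+1}$, and so $Q\in\cK$.

If $f\in H^1$ and $L_\pm f=g\in\cK$, then $f=T(cQ^2f+g)$ with $c\in\{1,3\}$. It follows first that $f$ lies in all Sobolev spaces, then that $f\in\cK_0$, and then by the same induction that $f\in\cK$.

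(b) Differentiating the equation of $\mu^{1/2}Q(\mu y)$ at $\mu=1$ gives $L_+\La Q=-Q$. Pairing this with $Q$ and using $L_+Q=-2Q^3$ gives $\int Q^4=2\|Q\|_{L^2}^2$. The identities $(F,\La Q)=e_1$ and $(G,Q')=-e_2$ follow from \eqref{eq:FG}. Moreover,
\[
 (\rho,Q)=-(L_+\rho,\La Q)=(F,\La Q).
\]
Differentiating $L_-F=\La Q$ gives $L_-F'-2QQ'F=\La(Q')+Q'$. Pairing this with $G$ gives \eqref{eq:id2}. Finally, $[L_-,\La]=L_--1+2Q\La Q$, and pairing $[L_-,\La]f$ with $f$ gives \eqref{eq:id3}.

(c) We first show that $L_+\geq0$ on $Q^\perp$. Suppose that $f\perp Q$ and $(L_+f,f)<0$. Since $L_+$ has only one negative eigenvalue, its form is nonnegative on the hyperplane $\{g:(L_+f,g)=0\}$. This hyperplane contains $\La Q$, and $(L_+\La Q,\La Q)=-(Q,\La Q)=0$. So $L_+\La Q$ is orthogonal to the hyperplane, and also to $f$. Then $L_+\La Q=0$, which is false.

Under the hypotheses of (c), both quadratic forms must therefore vanish. Then $f_2\in\R Q$, and $f_2=0$ because $(\rho,Q)\neq0$. Since $f_1$ minimizes the form of $L_+$ on $Q^\perp$, we have $L_+f_1\in\R Q$. Thus $f_1\in\operatorname{span}\{\La Q,Q'\}$. By parity and \eqref{eq:id1}, the conditions $f_1\perp F,G$ force $f_1=0$.
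\end{proof}

\section{Estimates for the nonlocal operator}\label{app:op}

\subsection{Proof of Lemma \ref{lem:map}}

The statements on products follow from the Leibniz rule, and the statement on $\Omega$ from the definition of $\cX^k$. Let $\Theta=m^2R^2(m^2R^2-\Delta)^{-1}$, with $\Theta=0$ if $m=0$. The operator $e^{-tB^2}$ is convolution with a nonnegative kernel of integral at most $1$. By subordination, the same is true of $e^{-tB}$, $(1+B)^{-1}$ and $\Theta$. The formula $B=c\int_0^\infty(1-e^{-tB^2})\,t^{-3/2}dt$ gives
\[
 \|Bf\|_{L^p}\les\|f\|_{L^p}+\|h^2\Delta f\|_{L^p},\qquad p=2,\infty .
\]
These operators commute with $h\pa_{x_j}$, $\e\pa_b$, $\e\pa_v$ and $\e^2\pa_\beta$. The remaining commutators are
\begin{align*}
 [h\pa_h,B]&=B,&[R\pa_R,B]&=\Theta B,&[\Omega,B]&=-h(1-\Theta)B,\\
 [h\pa_h,\Theta]&=0,&[R\pa_R,\Theta]&=2\Theta(1-\Theta),&[\Omega,\Theta]&=2h\Theta(1-\Theta).
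\end{align*}
So every iterated commutator of $B$ is $B$ times a polynomial in $h$ and $\Theta$. Every iterated commutator of $(1+B)^{-1}$ is a polynomial in $h$, $\Theta$ and $(1+B)^{-1}$. The lemma follows. \qed

\subsection{Proof of Lemma \ref{lem:lift}}

We write $f_h(r)=f((r-1)/h)$. The operators $h\pa_h$ and $h\pa_r$ act on $f_h$ as $-y\pa_y$ and $\pa_y$ act on $f$, and these preserve $\cK$. Hence $\zeta(r)f_h(r)\in\cX^0$ for every $\zeta\in C_c^\infty((0,\infty))$. This gives $Jf\in\cX^0$ and the first identity in \eqref{eq:J1}. The second statement follows from
\[
 \Omega Jf=J(f')+hJ(yf')+h(r\chi'-n\chi)r^{-n}f_h .
\]
The third holds because $\int_{|y|\geq1/(4h)}\la y\ra^{-4}dy\les h^3$. For \eqref{eq:J2}, note that $\chi^2r^{1-d}-1+(d-1)(r-1)$ is $(r-1)^2=h^2y^2$ times a smooth function, and that $y^2g\in\cK$.

It remains to prove \eqref{eq:J3}. We compare the two square roots through their wave groups, using finite speed of propagation as in \cite{CGT}.

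\vspace{0.05in}
\textbf{Step 1. Decomposition.} Let $\theta\in C_c^\infty((-\frac18,\frac18))$ be even and equal to $1$ near $0$. For $\mu\geq0$,
\[
 \mu=\frac1\pi\int_\R\frac{1-\cos t\mu}{t^2}\,dt=I(\mu)+c_0-\phi(\mu),
\]
where
\[
 I(\mu)=\frac1\pi\int\theta\,\frac{1-\cos t\mu}{t^2}\,dt,\qquad
 \phi(\mu)=\frac1\pi\int\frac{1-\theta}{t^2}\cos t\mu\,dt,\qquad c_0=\phi(0).
\]
Integration by parts gives $|(\mu\pa_\mu)^j\phi|\les_{j,N}\la\mu\ra^{-N}$ for all $j$ and $N$.

Let $A_R=\sqrt{m^2R^2-\Delta}$ on $\R^d$, and let $D_r=|\pa_r|$ on the line. For $g$ supported in $[\frac38,\frac{13}8]$, put $\iota g(x)=|x|^{-n}g(|x|)$. On such functions, $\iota$ is bounded from $H^\sigma(\R)$ to $H^\sigma(\R^d)$ for every real $\sigma$. For $\sigma\geq0$ this is clear, and for $\sigma<0$ it follows by duality.

Take $g=\chi f_h$, so that $Jf=\iota g$. For all $j$ and $l$,
\begin{equation}\label{eq:L1}
 \|(h\pa_h)^j(h\pa_r)^lg\|_{L^1}\les h .
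\end{equation}
By finite speed of propagation, $I(D_r)g$ and $I(A_R)\iota g$ are supported in $\frac38\leq r\leq\frac{13}8$. We decompose
\begin{gather*}
 BJf-J(Df)=K_1+K_2+K_3,\\
 K_1=h\big(I(A_R)\iota g-\iota I(D_r)g\big),\qquad K_2=-h\,\phi(A_R)\iota g,\qquad
 K_3=\iota\big(h(I(D_r)+c_0)g-\chi\,(Df)_h\big).
\end{gather*}
Note that a bound $O(h^2)$ in $L^2(\R^d)$ means a bound $O(h^{3/2})=O(\e^3)$ for $\|\cdot\|_h$.

\vspace{0.05in}
\textbf{Step 2. Estimate of $K_1$.} Let $V=m^2R^2+n(n-1)r^{-2}$. By \eqref{eq:lap} and Duhamel's formula, for $|t|\leq\frac18$,
\[
 \cos(tA_R)\iota g-\iota\cos(tD_r)g=-\int_0^t\frac{\sin((t-t')A_R)}{A_R}\,\iota\big(V\cos(t'D_r)g\big)\,dt' .
\]
The multiplier $\sin(tA_R)/A_R$ maps $H^{l-3/4}$ to $H^l$ with norm $O(|t|^{1/4})$. So do its derivatives in $R$. The left side is therefore $O(|t|^{5/4})\|g\|_{H^{l-3/4}}$ in $H^l$, and this is integrable against $\theta(t)t^{-2}dt$. Since $L^1(\R)\subset H^{-3/4}(\R)$, \eqref{eq:L1} gives
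\[
 \|(h\nabla)^lK_1\|_{L^2}\les h^{1+l}\|g\|_{H^{l-3/4}}\les h\sum_{j\leq l}\|(h\pa_r)^jg\|_{L^1}\les h^2 .
\]
The same bound holds after any parameter derivatives. The function $K_1$ is radial and supported in a fixed annulus. So these bounds also control $\Omega$ and, by \eqref{eq:sob}, the $L^\infty$ norms. Thus $K_1\in\cX^3$.

\vspace{0.05in}
\textbf{Step 3. Estimate of $K_2$.} The symbol of $\phi(A_R)$ is bounded and rapidly decreasing. It remains so after any number of applications of $R\pa_R$ and of the radial vector field in frequency. Hence $\phi(A_R)$ and its iterated commutators with $R\pa_R$ and $x\cdot\nabla$ map $L^1$ to $L^2\cap L^\infty$. By \eqref{eq:L1}, $\|PK_2\|_{L^2\cap L^\infty}\les h^2$ for every product $P$ in the definition of $\cX^3$. Thus $K_2\in\cX^3$.

\vspace{0.05in}
\textbf{Step 4. Estimate of $K_3$.} Since $hD_rf_h=(Df)_h$, we have
\[
 h(I(D_r)+c_0)g-\chi\,(Df)_h=h\,\phi(D_r)g-hD_r\big((1-\chi)f_h\big)+(1-\chi)(Df)_h .
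\]
Both $f$ and $Df$ belong to $\cK$. So $(1-\chi)f_h$ and $(1-\chi)(Df)_h$ are $O(h^2)$ in every $H^l(\R)$. The same is true of $h\,\phi(D_r)g$, by \eqref{eq:L1}. These bounds are preserved by $h\pa_h$. Since the left side is supported in $[\frac38,\frac{13}8]$, we get $K_3\in\cX^3$. This proves \eqref{eq:J3}. \qed

\end{document}
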